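\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\def\ve{\varepsilon}
\def\W{\mathcal W}
\def\U{\mathcal U}
\def\id{{\rm id}}
\def\loc{{\rm loc}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}

\begin{document}
\title{Stability of Center Foliations with and without Plaque Expansivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hirsch, Pugh and Shub proved that a plaque expansive center foliation is
structurally stable. We show that the converse is false. There is a smooth
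partially hyperbolic diffeomorphism $f$ that is not plaque expansive, although
every diffeomorphism $C^1$-close to $f$ is dynamically coherent, has a uniquely
integrable center bundle, and is leaf conjugate to $f$. The center foliation of
$f$ is not topologically stable, and it is not structurally stable for $f^2$.
We also identify what plaque expansivity means. For dynamically coherent systems
it is equivalent to topological quasi-stability along the center leaves, and to
structural quasi-stability of the product with a strong Anosov automorphism.
If the center is one dimensional and its orientation is preserved, it is
equivalent to structural quasi-stability in every $C^r$ topology.
\end{abstract}

\section{Introduction}

The purpose of this paper is to find out which condition on a center foliation
is responsible for its stability.

An Anosov diffeomorphism is structurally stable and topologically stable. For a
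partially hyperbolic diffeomorphism $f$, the corresponding properties can only
hold modulo motions along the center. Hu and Zhu \cite{HZ} proved that if the
center foliation $\W^c$ is $C^1$, then for each homeomorphism $g$ $C^0$-close to
$f$ there is a continuous map $\pi$ near the identity such that
\begin{equation}\label{qc}
\pi(g(x))\ \text{ lies in the local center leaf of }\ f(\pi(x)),\qquad x\in M,
\end{equation}
and that $\pi$ can be taken to be a homeomorphism when $g$ is $C^1$-close to $f$.
They call these properties topological and structural \emph{quasi-stability}.

Center foliations are rarely $C^1$, and the classical substitute for smoothness
is \emph{plaque expansivity}. It implies structural stability by the theorem of
Hirsch, Pugh and Shub \cite{HPS}, and topological stability by a recent theorem
of Li, Morales and Shin \cite{LMS}. It is known for $C^1$ foliations \cite{HPS},
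for discretized Anosov flows \cite{Mar}, and in the other cases listed in
\cite{PSW}. Two questions have accompanied this theory.
\begin{enumerate}
\item[(1)] Is every center foliation plaque expansive?
\item[(2)] Is plaque expansivity necessary for structural stability?
\end{enumerate}
The first goes back to \cite{HPS} and is known as the plaque expansivity
conjecture; see \cite{RRU1,PSW,Mar,LMS}. The second is raised by Berger
\cite[Appendix C]{Be1} and Potrie \cite[Section 1.4.1]{Po}.

In Theorem A we answer (2) in the negative, and hence also (1). The center
foliation in our example has all the persistence that plaque expansivity would
give it, and more: the center bundle of every $C^1$ perturbation is uniquely
integrable. So neither unique integrability nor stable dynamical coherence
implies plaque expansivity. The example also separates the stability theory of
foliations from that of diffeomorphisms. A $C^1$ structurally stable
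diffeomorphism is topologically stable, and its iterates are structurally stable
(\cite{Mane}, \cite{Ni}). Both statements fail for our foliation.

The remaining theorems are converses that do hold. Theorem B says that the
topological quasi-stability of \cite{HZ} along the center leaves holds exactly
when $f$ is plaque expansive. Theorem C says that $f$ is plaque expansive exactly
when its product with a strong Anosov automorphism is structurally quasi-stable.
Theorem D gives a positive answer to (2) when the center is one dimensional and
its orientation is preserved.

The example rests on a parity obstruction. Near an interval on which $f$ acts as
a reflection, a pseudo-orbit can drift from one end to the other and so change
its phase. An orbit of a $C^1$ perturbation cannot, because the fixed point in
the middle persists. We build a foliation for which this change of phase is the
only way to keep two leaves from separating.

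Several ideas are borrowed. Letting the bundles exchange roles between a
repelling and an attracting submanifold comes from Rodriguez Hertz, Rodriguez
Hertz and Ures \cite{RRU2}. Deducing unique integrability from the growth of
lengths follows Brin \cite{Br}. Realizing pseudo-orbits by $C^0$ perturbations
follows \cite{NS,Wa}, and Theorem C is in the spirit of Franks' time dependent
stability \cite{Fr}. The push along the center in Theorem D is the perturbation
of Gan and Shi \cite{GS} and Shi and Wang \cite{SW}. The linear estimate in
Sublemma \ref{linear} is a version for sequences of the one in \cite{HZ}.

Section \ref{S2} contains the definitions and the statements. The example is
constructed in Section \ref{S3}. Section \ref{S4} proves Theorem B, and Section
\ref{S5} proves Theorems C and D.

\section{Definitions, statement of results and notations}\label{S2}

Let $M$ be a closed connected Riemannian manifold. A diffeomorphism $f$ of $M$ is
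\emph{partially hyperbolic} if there is a continuous invariant splitting
$TM=E^s\oplus E^c\oplus E^u$ into nontrivial bundles such that, for a suitable
metric and all unit vectors $v^*\in E^*_x$,
$$
\|Dfv^s\|<\|Dfv^c\|<\|Dfv^u\|,\qquad \|Dfv^s\|<1<\|Dfv^u\|.
$$
It is \emph{absolutely} partially hyperbolic if the three rates are separated by
constants that do not depend on $x$, as in \cite{HZ}. A \emph{center foliation}
$\W^c$ is an invariant foliation with $C^1$ leaves tangent to $E^c$. The bundle
$E^c$ is \emph{uniquely integrable} if it has a center foliation and every $C^1$
curve tangent to $E^c$ lies in a leaf. We call $f$ \emph{dynamically coherent} if
there are invariant foliations $\W^{cs}$ and $\W^{cu}$ tangent to
$E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. In that case $\W^c$ is their
intersection.

We write $\W^*_\ve(x)$ for the closed $\ve$-ball in the leaf of $x$. A
\emph{plaque} is a ball $\W^*_\loc(x)=\W^*_{\rho_0}(x)$, where $\rho_0$ is small
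and fixed. A \emph{center $\delta$-pseudo-orbit} is a sequence $(x_n)_{n\in\Z}$
with $x_{n+1}\in\W^c_\delta(f(x_n))$. A sequence $(y_n)$
\emph{$\delta$-shadows} $(x_n)$ if $d(x_n,y_n)\le\delta$ for all $n$.

\begin{definition}
$f$ is \emph{plaque expansive} if there is $\delta>0$ such that
$y_0\in\W^c_\loc(x_0)$ whenever $(x_n)$ and $(y_n)$ are center
$\delta$-pseudo-orbits that $\delta$-shadow each other.
\end{definition}

The precise form of \eqref{qc} is
\begin{equation}\label{pi}
d(\pi,\id)<\ve,\qquad \pi(g(x))\in\W^c_\ve(f(\pi(x)))\quad\text{for all }x\in M.
\end{equation}

\begin{definition}
$f$ is \emph{topologically quasi-stable along $\W^c$} if for each $\ve>0$, every
homeomorphism $g$ sufficiently $C^0$-close to $f$ admits a continuous map $\pi$
satisfying \eqref{pi}. It is \emph{$C^r$ structurally quasi-stable} if for each
$\ve>0$, every diffeomorphism $g$ sufficiently $C^r$-close to $f$ admits a
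homeomorphism $\pi$ satisfying \eqref{pi}.
\end{definition}

We use the following known result. Only its last sentence requires plaque
expansivity.

\begin{theorem}[{\cite[Theorems 6.1, 6.8, 7.1]{HPS}; see also \cite{Be2,BBI}}]\label{hps}
Let $f$ have a center foliation and let $\ve>0$. For every $g$ sufficiently
$C^1$-close to $f$ there are a continuous map $h:M\to M$ and a homeomorphism $F$
of $M$ such that
$$
d(h,\id)<\ve,\qquad g\circ h=h\circ F,\qquad F(x)\in\W^c_\ve(f(x)).
$$
On each center leaf, $h$ is a $C^1$ immersion tangent to $E^c_g$ and $\ve$-close
to the inclusion in the $C^1$ sense. The local strong stable (unstable) manifolds
of $g$ through the image of a plaque form a $C^1$ disk tangent to $E^{cs}_g$
(to $E^{cu}_g$). If $f$ is plaque expansive, then $h$ is a homeomorphism.
\end{theorem}

When $h$ is a homeomorphism, $h(\W^c)$ is a center foliation of $g$, the map $h$
is a \emph{leaf conjugacy}, and $\pi=h^{-1}$ satisfies \eqref{pi}. Conversely,
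Lemma \ref{shadow} shows that $h$ is injective as soon as some homeomorphism
satisfies \eqref{pi} with $\ve$ small. So structural quasi-stability is the same
as structural stability, or persistence, of $\W^c$ in the sense of \cite{HPS}.

\begin{ThmA}
There is a $C^\infty$ absolutely partially hyperbolic diffeomorphism $f$ of a
closed $10$-dimensional manifold with the following properties.
\begin{enumerate}
\item[{\rm(a)}] Every $g$ in a $C^1$ neighborhood of $f$ is dynamically coherent,
and $E^c_g$ is uniquely integrable.
\item[{\rm(b)}] $f$ is $C^1$ structurally quasi-stable. Every $g$ close to $f$ is
leaf conjugate to $f$ by the map $h$ of Theorem \ref{hps}.
\item[{\rm(c)}] $f$ is not plaque expansive.
\item[{\rm(d)}] $f^2$ is not $C^\infty$ structurally quasi-stable.
\end{enumerate}
\end{ThmA}

By the next theorem, this $f$ is not topologically quasi-stable along $\W^c$.

\begin{ThmB}
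A dynamically coherent partially hyperbolic diffeomorphism is topologically
quasi-stable along $\W^c$ if and only if it is plaque expansive.
\end{ThmB}

The ``if'' part is due to \cite{LMS}, with a set-valued $\pi$. The new part is
the converse.

In the next statement, $A$ is a hyperbolic automorphism of $\T^2$, and the center
leaves of $f\times A^k$ are the sets $\W^c(x)\times\{z\}$.

\begin{ThmC}
Let $1\le r\le\infty$, and let $f$ be a $C^r$ partially hyperbolic diffeomorphism
with a center foliation. For all large $k$, the product $f\times A^k$ is $C^r$
structurally quasi-stable if and only if $f$ is plaque expansive.
\end{ThmC}

\begin{ThmD}
Let $1\le r\le\infty$, and let $f$ be a $C^r$ dynamically coherent partially
hyperbolic diffeomorphism. Suppose that $E^c$ is one dimensional and has an
orientation preserved by $Df$. Then $f$ is $C^r$ structurally quasi-stable if and
only if it is plaque expansive.

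Moreover, if $f$ is not plaque expansive, then it lies in the $C^r$ closure of a
$C^1$ open set of diffeomorphisms whose center bundles are not uniquely
integrable.
\end{ThmD}

\begin{remark}
In the setting of Theorem D, the counterexamples to question (1) with uniquely
integrable center therefore form a nowhere dense set. We do not decide whether
question (1) has a counterexample with one dimensional center. Nor do we claim
that property (c) in Theorem A persists under perturbation.
\end{remark}

Throughout, $C$ denotes a constant that may change from line to line. We put
$E^{su}=E^s\oplus E^u$ and $\Sigma(x)=\exp_x\{v\in E^{su}_x:\|v\|\le\rho_0\}$.

\section{Structural stability without plaque expansivity}\label{S3}

\subsection{The construction}

The manifold is
$$
M=N\times\T^2\times S^1,\qquad N=S\times S\times\R P^1,
$$
where $S$ is a three dimensional solvmanifold. We write its points as
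$p=(y,z,x)$ with $y=(u,v,q)$ and $q\in\R P^1=\R\cup\{\infty\}$.

\medskip\noindent\emph{The factor $S$.}
Let $\beta>1$ be an eigenvalue of a matrix in $SL(2,\Z)$, and let $(\xi,\zeta)$
be eigencoordinates on $\R^2$ for $\beta$ and $\beta^{-1}$. Let $S$ be the
quotient of $\tilde S=\R^2\times\R$ by the translations in $\Z^2$ and the map
$(\xi,\zeta,t)\mapsto(\beta^{-1}\xi,\beta\zeta,t+1)$, with the metric
$$
\beta^{2t}d\xi^2+\beta^{-2t}d\zeta^2+dt^2 .
$$
We call $t$ the \emph{height}. Note that $\|d\xi\|=\beta^{-t}$. The flow
$\Phi^\tau(\xi,\zeta,t)=(\xi,\zeta,t+\tau)$ preserves $\xi$, and for $\tau\ge0$
it does not expand $\ker d\xi$. The image $o\in S$ of the origin is fixed by
$\Phi^{\pm1}$.

Choose $e\in\Z^2$ with $\xi(e)>0$. By a partition of unity in $t$, there is a
smooth vector field $V$ on $S$, tangent to the torus fibers, with $d\xi(V)>0$
everywhere and $V=e$ for $|t|\le1/4$. Its time one map is the identity near $o$.
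Let $Y$ be a smooth vector field on $S$ with $dt(Y)<0$ on the fiber $t=1/2$, and
$Y=-(\log4)(\xi,\zeta,t)$ near $o$. We can take $Y$ as $C^0$-small as we like.
Denoting flows by superscripts, put
$$
T_s=V^s\circ Y^s\quad(0\le s\le1),\qquad T=T_1 .
$$
These maps lift to $\tilde S$ by continuity from $T_0=\id$. If $Y$ is small
enough, there are $c_0,\eta>0$ such that:
\begin{enumerate}
\item[(T1)] $\partial_s\xi(T_su)>0$, and $\xi(Tu)\ge\xi(u)+c_0\beta^{-t(u)}$;
\item[(T2)] if $j\in\Z$ and $t(u)\le j+\frac12$, then $t(Tu)\le j+\frac12-c_0$;
\item[(T3)] on $S$, in the coordinates $(\xi,\zeta,t)$ at $o$, we have $Tu=u/4$
for $|u|\le3\eta$.
\end{enumerate}
Let $D(\rho)=\{(u,v)\in S\times S:|u|,|v|\le\rho\}$. Fix a smooth function
$b:S\times S\to[0,9]$ with $b=0$ on $D(\eta)$ and $b=9$ outside $D(2\eta)$. Fix a
smooth function $c:\R P^1\to[0,1]$ with $c=0$ for $|q|\le4$ and $c=1$ for
$|q|\ge5$.

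\medskip\noindent\emph{The factor $\T^2$.}
Let $A$ be a large power of a fixed hyperbolic automorphism, so that
$A(z^u,z^s)=(\Lambda z^u,\Lambda^{-1}z^s)$ in eigencoordinates, with $\Lambda$
large. Let $R=\{|z^u|,|z^s|\le\delta_0\}$ be such that $3R$ embeds in $\T^2$.
Choose $\omega\in\Z^2\setminus\{0\}$ with $|\omega^s|<\delta_0/2$. Computing in
$\R^2$, put
$$
Q_0=\{z\in2R:Az\in2R\},\qquad Q_1=\{z\in2R:Az-\omega\in2R\}.
$$
Define $Q_0',Q_1'$ in the same way with $\frac32R$ in place of $2R$. For large
$\Lambda$, the strips $Q_0$ and $Q_1$ are disjoint and lie in
$\{|z^u|<\delta_0\}$, and $A$ maps them across $2R$ into $\{|z^s|<\delta_0\}$. So
$Q_0'$ and $Q_1'$ carry a full horseshoe. Moreover:
\begin{enumerate}
\item[(Q)] if three consecutive points of a pseudo-orbit of $A$ with sufficiently
small jumps lie in $Q_0\cup Q_1$, then the middle one lies in $Q_0'\cup Q_1'$.
\end{enumerate}
Fix smooth functions $\alpha,\gamma:\T^2\to[0,1]$ with $\alpha=0$ on $Q_0$,
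$\alpha=1$ on $Q_1$, $\gamma=0$ on $Q_0'\cup Q_1'$, and $\gamma=1$ outside
$Q_0\cup Q_1$.

For $z\in\T^2$ define a diffeomorphism $P_z(u,v,q)=(u',v',q')$ of $N$ by
\begin{equation}\label{P}
u'=\Phi^{-\alpha-k}v,\qquad v'=\Phi^{\alpha-k}u,\qquad
q'=6\alpha-\bigl(1+(1-\alpha)\,b(u',v')\bigr)q,
\end{equation}
where $\alpha=\alpha(z)$ and $k=3(c(q)+\gamma(z))\in[0,6]$. Note that $P_z$
exchanges the two copies of $S$.

\medskip\noindent\emph{The factor $S^1$.}
Write $x=(x_1,x_2)$ for points of the unit circle. For $\lambda>1$ put
$$
\sigma(x)=\frac{(x_1,-\lambda x_2)}{|(x_1,-\lambda x_2)|},\qquad
X=\frac{x_2}{x_1},\qquad m=\log_\lambda|X|\in[-\infty,+\infty].
$$
Thus $\sigma$ sends $X$ to $-\lambda X$ and $m$ to $m+1$, and it reverses the
sign of $x_2$. Let $Z=\{x_2=0\}=\{m=-\infty\}\subset M$.

Choose a smooth function $s(m)$ with $s=1$ for $m\le0$, $s=0$ for $m\ge2$, and
$s'<0$ on $(0,2)$, with $s(1)$ as small as required in Lemma \ref{Xi}. Choose a
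smooth function $a(m)$ with $a=0$ for $m\le3$ and $a=a_0$ for $m\ge4$. Let
$G_x:N\to N$ apply $\Phi^{a(m)}$ to the second copy of $S$ if $x_2\ge0$, and to
the first copy if $x_2<0$. We define
\begin{equation}\label{f}
f(u,v,q,z,x)=\bigl(G_xP_z(T_{s(m)}u,\,T_{s(m)}v,\,q),\ Az,\ \sigma(x)\bigr).
\end{equation}
This is a $C^\infty$ diffeomorphism, since $s$ and $a$ are constant near
$m=\pm\infty$. On $\{m\le0\}$ it is the product of $\sigma$ and a diffeomorphism
$f_0$ of $N\times\T^2$.

The constants are chosen in the following order. Let $C_0\ge1$ bound the
derivatives of all the maps $(u,v,q)\mapsto P_z(T_su,T_sv,q)$. Take $\lambda$ and
$a_0$ with
\begin{equation}\label{const}
\lambda\ge8C_0,\qquad \beta^{a_0-8}\ge8C_0 .
\end{equation}
Let $C_1\ge C_0$ bound the derivatives of $f^{\pm1}$ along the fibers
$N\times\{z\}\times S^1$. The point $z$ enters the fiber maps only through the
values $\alpha(z),\gamma(z)\in[0,1]$, so $C_0$ and $C_1$ can be chosen
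independently of $A$. Finally take $\Lambda>3C_1$.

\medskip\noindent\emph{The function $\Xi$.}
Let $\tilde M$ be the cover of $M$ obtained by replacing both copies of $S$ by
$\tilde S$. Formulas \eqref{P} and \eqref{f} define a lift of $f$. Maps close to
$f$ or to the identity are lifted accordingly, and we use the same letters for
the lifts.

For $p\notin Z$, the \emph{active coordinate} of $p$ is $u$ if $x_2>0$, and $v$
if $x_2<0$. Let $\xi(p)$ and $t(p)$ be the values of $\xi$ and $t$ on it. Since
$f$ exchanges both the two copies of $S$ and the signs of $x_2$, it acts on the
active coordinate by
\begin{equation}\label{active}
\Phi^{\pm\alpha-k+a(m)}\circ T_{s(m)},
\end{equation}
where $\pm$ is the sign of $x_2$. Hence $\xi$ does not decrease along orbits, and
it is constant once $m\ge2$. So
$$
\Xi(p)=\lim_{n\to\infty}\xi(f^np)
$$
is a smooth function on $\tilde M\setminus Z$, and
\begin{equation}\label{Xiprop}
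\Xi\circ f=\Xi,\qquad \Xi\ge\xi,\qquad \Xi=\xi\ \text{ on }\{m\ge2\}.
\end{equation}
A deck transformation changes $\xi$ and $\Xi$ by the same increasing affine map,
and it preserves $\beta^t(\Xi-\xi)$.

\subsection{Proof of Theorem A}

The proof uses three lemmas from Section \ref{S33}. Lemma \ref{height} depends
only on the formulas above, and Lemma \ref{Xi} depends only on Lemma
\ref{height}. Lemma \ref{escape} is not used before Step 4.

\begin{proof}[Proof of Theorem A]
\emph{Step 1. The center foliation.}
By \eqref{Xiprop}, $\Xi$ is a submersion on each fiber $\{z={\rm const}\}$. So the
level sets of $(z,\Xi)$ define a smooth invariant foliation of $M\setminus Z$.
We add the leaves $N\times\{z\}\times\{(\pm1,0)\}$, which fill $Z$, and call the
result $\W^c$.

By Lemma \ref{Xi}, near $Z$ the function $\Xi$ is strictly decreasing in $|X|$ on
each side of $Z$, and $\Xi\to+\infty$ as $X\to0$. This convergence is locally
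uniform, because it is monotone. Near a point of $Z$, put
$\Theta={\rm sgn}(X)/\Xi$ off $Z$ and $\Theta=0$ on $Z$. Then $\Theta$ is
continuous and strictly increasing in $X$. So $(y,z,\Theta)$ is a topological
chart in which the leaves are the level sets of $(z,\Theta)$.

In $\{m\le0\}$ the leaves are locally graphs of $X$ over $N$. Their slopes are
bounded on the compact set $\{-1\le m\le0\}$, and $f^{-1}$ multiplies slopes by
at most $C_0/\lambda<1$. So the slopes tend to zero at $Z$. Hence $\W^c$ is a
foliation with smooth leaves tangent to a continuous bundle $E^c$.

\smallskip
\emph{Step 2. Partial hyperbolicity.}
The bundle $E^c$ has codimension one in the invariant bundle
$\mathcal V=T(N\times S^1)$. On $Z$ we have $\|Df|_{E^c}\|\le C_0$, and
$\mathcal V/E^c$ is expanded by $\lambda$. On $\{m=+\infty\}$ we have
$E^c=\mathcal V\cap\ker d\xi$. There $G_x$ does not expand $E^c$, so again
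$\|Df|_{E^c}\|\le C_0$. By \eqref{active}, the quotient is expanded there by
$\beta^{t(fp)-t(p)}\ge\beta^{a_0-7}$.

Every orbit spends a uniformly bounded number of steps outside any given
neighborhood of these two sets. By \eqref{const}, for $n\ge0$,
$$
\|Df^n|_{E^c}\|\le C(2C_0)^n,\qquad
\|Df^n|_{\mathcal V/E^c}\|\ge C^{-1}(4C_0)^n .
$$
By the graph transform, $E^c$ has a continuous invariant complement in
$\mathcal V$, which is expanded at the second rate. Since $\Lambda>3C_1$, there
are likewise invariant line bundles over the two eigendirections of $A$, with
rates $\Lambda^{\pm1}$. So $f$ is absolutely partially hyperbolic, with
$\dim E^s=1$, $\dim E^c=7$ and $\dim E^u=2$.

\smallskip
\emph{Step 3. $f$ is not plaque expansive.}
Fix $0<\delta<1/\lambda$. By compactness there is $C_\delta$ such that
\begin{equation}\label{Cdelta}
\Xi-\xi\le C_\delta\beta^{-t}\quad\text{on }\{|X|=\delta\}.
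\end{equation}
Let $J$ be a large integer. Let $(z_n)$ be the periodic orbit of $A$ with
$z_n\in Q_1'$ for $n\in2J\Z$ and $z_n\in Q_0'$ otherwise. We define a sequence
$$
p_n=(o,o,q_n,z_n,(1,0))\in Z .
$$
Start with $q_0=3$, apply $f$, and add $6/J$ to $q$ after every second step. As
long as $|q|\le3$, we have $k=0$ and $b=0$, so the point $(o,o)$ is preserved.
The map on $q$ is $q\mapsto6-q$ at the times in $2J\Z$, and $q\mapsto-q$ at the
other times. Thus $q_1=3$ and $q_{2i}=-3+6i/J$ for $1\le i\le J$. In particular
$q_{2J}=3$. So $(p_n)_{n\in\Z}$ is a periodic center pseudo-orbit, with jumps at
most $C/J$.

Lift it to $\tilde M$, starting with $u$ at the origin. Let $\xi_n$ and $t_n$ be
the values of $\xi$ and $t$ on $u$ for even $n$, and on $v$ for odd $n$. All the
visits to $Q_1$ occur at even times, so
$$
t_n=\lceil n/2J\rceil,\qquad \xi_{n+1}=\xi_n+\xi(e)\beta^{-t_n}.
$$
Hence $\xi_n$ increases to a finite limit $\xi_\infty$. Keeping only the $2J$
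later terms of height $t_n+1$, we get, for large $J$ and all $n\in\Z$,
\begin{equation}\label{gap}
\xi_\infty-\xi_n\ge2J\,\xi(e)\beta^{-t_n-1}>C_\delta\beta^{-t_n}.
\end{equation}

Now move $p_n$ off $Z$, changing only $X$, to the side where $X$ has the sign
$(-1)^n$. The active coordinate then has the values $\xi_n$ and $t_n$. By
\eqref{Cdelta}, \eqref{gap} and Lemma \ref{Xi}, there is exactly one such point
$p_n'$ with $m\le0$ and $\Xi(p_n')=\xi_\infty$, and it satisfies $0<|X|<\delta$.

The same argument applies to each point of the $q$-segment from $f(p_n)$ to
$p_{n+1}$. It lifts this segment to a path in a center leaf that ends at
$p'_{n+1}$. The path starts at $f(p_n')$, because $\Xi\circ f=\Xi$. Its length is
at most $C/J$, by the bound on the slopes.

So $(p_n)$ and $(p_n')$ are center pseudo-orbits with jumps at most $C/J$, and
they $\delta$-shadow each other. They lie on different leaves, since $p_0\in Z$
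and $p_0'\notin Z$. As $\delta$ is arbitrarily small and $J$ is arbitrarily
large, this proves (c).

\smallskip
\emph{Step 4. Structural stability.}
Let $g$ be $C^1$-close to $f$, and take $h$ and $F$ from Theorem \ref{hps} with
$\ve$ small. The map $F$ differs from $f$ by a short motion in the leaves.
Therefore $F$ covers $A$, preserves $Z$, and satisfies $\Xi\circ F=\Xi$. The set
$\{m>5\}$ is forward invariant under $F$, and by \eqref{active}
\begin{equation}\label{up}
t(Fp)\ge t(p)+a_0-8\quad\text{on }\{m>5\}.
\end{equation}
By Lemma \ref{escape}, every $F$-orbit outside $Z$ enters this set.

Suppose that $h(p)=h(p')$. Then $F^np$ and $F^np'$ have the same image under $h$,
so they are $2\ve$-close for all $n\in\Z$, and so are suitable lifts. Since $A$
is expansive, they have the same $z$-coordinate. If both points lie in $Z$, they
lie in one plaque. Otherwise both orbits enter $\{m>5\}$, and by \eqref{up}
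$$
|\Xi(p)-\Xi(p')|=|\xi(F^np)-\xi(F^np')|\le C\beta^{-t(F^np)}\longrightarrow0 .
$$
So $F^np$ and $F^np'$ lie in one plaque for large $n$. Since $h$ is injective on
plaques, $p=p'$ in both cases. A continuous injection of a closed connected
manifold into itself is a homeomorphism. This proves (b).

\smallskip
\emph{Step 5. Unique integrability and coherence.}
Let $\mathcal F^{cs}$ be the topological foliation given locally by the level
sets of $(z^u,\Xi)$, or of $(z^u,\Theta)$ near $Z$. Let $\mathcal F^{cu}$ be given
locally by the level sets of $z^s$. Both are $F$-invariant. They have dimensions
$8$ and $9$, and they intersect in $\W^c$.

Let $\Gamma$ be a compact $C^1$ arc tangent to $E^{cs}_g$. We claim that
$h^{-1}\Gamma$ lies in a leaf of $\mathcal F^{cs}$. If $g$ is close to $f$, the
length of $g^n\Gamma$ is at most $C(3C_0)^n$ for $n\ge0$. Also, $g^n\Gamma$ is
pointwise $\ve$-close to $F^nh^{-1}\Gamma$. Lifting $z$ to $\R^2$, we see that the
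oscillation of $z^u$ along $h^{-1}\Gamma$ is at most $C(3C_0)^n\Lambda^{-n}$. So
it is zero.

Next suppose that $h^{-1}\Gamma$ misses $Z$. By Lemma \ref{escape} and
compactness, some iterate of it lies in $\{m>5\}$. By \eqref{up}, the height on
$F^nh^{-1}\Gamma$ and on $g^n\Gamma$ is then at least $(a_0-8)n-C$ for large $n$.
Since $\|d\xi\|=\beta^{-t}$, the oscillation of $\Xi$ along $h^{-1}\Gamma$ is at
most
$$
C(3C_0)^n\beta^{-(a_0-8)n},
$$
which tends to zero by \eqref{const}. So $\Xi$ is constant along $h^{-1}\Gamma$.
For a general $\Gamma$, apply this to its subarcs. Since $\Xi\to\infty$ at $Z$,
the curve $h^{-1}\Gamma$ either misses $Z$ or lies in $Z$. The claim follows.

If $\Gamma$ is tangent to $E^{cu}_g$, then $g^{-n}\Gamma$ has length at most
$C(2C_1)^n$. As above, $z^s$ is constant along $h^{-1}\Gamma$, so $h^{-1}\Gamma$
lies in a leaf of $\mathcal F^{cu}$. Consequently every curve tangent to $E^c_g$
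lies in a leaf of $h(\W^c)$.

By Theorem \ref{hps}, through each point there passes a $C^1$ disk tangent to
$E^{cs}_g$. By the claim it lies in a leaf of $h(\mathcal F^{cs})$, and by
invariance of domain it is open in that leaf. So $h(\mathcal F^{cs})$ is a
$g$-invariant foliation with $C^1$ leaves tangent to $E^{cs}_g$. The same holds
for $h(\mathcal F^{cu})$ and $E^{cu}_g$. This proves (a), including the case
$g=f$.

\smallskip
\emph{Step 6. The square.}
Let $g_J$ be $f^2$ followed by the translation $q\mapsto q+6/J$. Then
$g_J\to f^2$ in the $C^\infty$ topology. The sequence $(p_{2n})$ of Step 3 is an
orbit of $g_J$. It is shadowed by $(p_{2n})$ and $(p'_{2n})$, which are center
pseudo-orbits of $f^2$ on different leaves. Now (d) follows from Lemma
\ref{shadow} below, applied to $f^2$.
\end{proof}

\subsection{The function $\Xi$ and the parity obstruction}\label{S33}

\begin{lemma}\label{Xi}
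If $s(1)$ is small enough, then $\partial\Xi/\partial m<0$ for $-\infty<m\le1$.
Moreover, $\Xi\to+\infty$ as $m\to-\infty$, for fixed $(y,z)$ and $x$ in a fixed
quadrant.
\end{lemma}

\begin{proof}
Let $0\le m\le1$, and let $u$ denote the active coordinate. By \eqref{active},
$$
\Xi=\xi\bigl(T_{s(m+1)}\Phi^\tau T_{s(m)}u\bigr),
$$
where $\tau=\pm\alpha-k\in[-7,1]$ does not depend on $m$. Therefore
$$
\frac{\partial\Xi}{\partial m}
=s'(m+1)\,d\xi\bigl(\partial_sT_s|_{s(m+1)}\bigr)
+s'(m)\,d\xi\bigl(DT_{s(m+1)}\,D\Phi^\tau\,\partial_sT_s|_{s(m)}\bigr).
$$
The factor multiplying $s'(m+1)$ is positive by (T1). The factor multiplying
$s'(m)$ is positive if $s(m+1)$ is replaced by $0$, again by (T1), since $\Phi$
preserves $\xi$. By compactness it stays positive when $s(m+1)\le s(1)$ is small.
This condition on $s(1)$ involves only $V$ and $Y$.

The numbers $s'(m)$ and $s'(m+1)$ are nonpositive and not both zero. So
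$\partial\Xi/\partial m<0$ on $\{0\le m\le1\}$. The inequality extends to $m<0$,
because there $f=f_0\times\sigma$ and $\Xi\circ f=\Xi$.

If $m(p)\le-n$, then (T1) and \eqref{Xiprop} give
$$
\Xi(p)\ge\xi(p)+c_0\sum_{j=0}^{n-1}\beta^{-t(f^jp)}.
$$
These $n$ iterates have the same $(y,z)$-coordinates as the $f_0$-orbit of
$(y,z)$, which is an orbit in $Z$. Its heights are bounded above by Lemma
\ref{height}, applied to $g=f$. So the sum tends to infinity with $n$.
\end{proof}

\begin{lemma}\label{escape}
Let $g$ be $C^1$-close to $f$, and let $F$ be as in Theorem \ref{hps} with $\ve$
small. Then every forward $F$-orbit in $M\setminus Z$ enters $\{m>5\}$.
\end{lemma}

\begin{proof}
Since $F$ is $C^0$-close to $f$, an orbit that meets $\{m\ge-1\}$ enters
$\{m>5\}$. Suppose that $p_n=F^np$ stays in $\{-\infty<m<-1\}$ for $n\ge0$. Then
the $g$-orbit $h(p_n)$ stays in $\{m\le0\}$. By Lemma \ref{height}, the heights
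$t(p_n)$ are bounded above.

The point $p_{n+1}$ is $\ve$-close to $f(p_n)$, lies on the same side of $Z$, and
its height differs from $t(p_n)$ by a bounded amount. So (T1) gives
$$
\xi(p_{n+1})\ge\xi(p_n)+(c_0-C\ve)\beta^{-t(p_n)}.
$$
Hence $\xi(p_n)\to+\infty$. This contradicts $\xi(p_n)\le\Xi(p_n)=\Xi(p)$.
\end{proof}

The next lemma is where orbits of $C^1$ perturbations differ from the
pseudo-orbit of Step 3, whose height tends to infinity.

\begin{lemma}\label{height}
Let $g$ be sufficiently $C^1$-close to $f$. Let $p_n=(u_n,v_n,q_n,z_n,x_n)$,
$n\ge0$, be an orbit of $g$ in $\tilde M$ that stays in $\{m\le0\}$. Then
$t(u_n)$ and $t(v_n)$ are bounded above.
\end{lemma}

\begin{proof}
Let $t_n=t(u_n)$ for even $n$ and $t_n=t(v_n)$ for odd $n$. We bound this
sequence. The complementary one is treated in the same way, with the parities
exchanged. Let $j_n=\lceil t_n-\frac12\rceil$, so that $t_n\le j_n+\frac12$. By
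(T2) and \eqref{P}, if $g$ is close enough to $f$,
\begin{equation}\label{jn}
j_{n+1}\le j_n+\lceil\tau_n\rceil,\qquad
\tau_n=(-1)^n\alpha(z_n)-3\bigl(c(q_n)+\gamma(z_n)\bigr).
\end{equation}

Call a time $n$ \emph{bad} if $z_n\notin Q_0\cup Q_1$ or $|q_n|\ge5$. If $n$ is
not bad, call it a \emph{gate} if $z_n\in Q_1$, and \emph{quiet} if $z_n\in Q_0$.
Then
$$
\lceil\tau_n\rceil\le-2\ \text{ (bad)},\qquad
\lceil\tau_n\rceil\le(-1)^n\ \text{ (gate)},\qquad
\lceil\tau_n\rceil\le0\ \text{ (quiet)}.
$$

\emph{Claim. Let $n<n'$ be gates with only quiet times between them, and suppose
that $n'+1$ is not bad. Then $n'-n$ is odd.}

The claim implies the lemma. In an interval without bad times, consecutive gates
have opposite parities, except possibly for the last pair. So $j_n$ increases by
at most $2$ over such an interval. The bad time that follows cancels this gain.
Hence $j_n\le j_0+2$ for all $n$.

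We prove the claim. We may assume that, whenever $|q_{i+1}|<5$, it differs by
less than $0.1$ from the $q$-coordinate of $f(p_i)$. At a gate, $f$ acts by
$q\mapsto6-q$. None of $n,n+1,n',n'+1$ is bad, so
$$
q_{n+1}>6-5-0.1=0.9,\qquad q_{n'}>0.9 .
$$
Suppose that $n'-n$ is even, and put $\hat q_i=(-1)^{i-n-1}q_i$. Then
$\hat q_{n+1}>0.9$ and $\hat q_{n'}<-0.9$. Let $i_0$ be the last time in
$[n+1,n']$ with $\hat q_{i_0}\ge0.9$. Let $i_1$ be the first later time with
$\hat q_{i_1}\le-0.9$. Then $|q_i|<0.9$ for $i_0<i<i_1$.

The time $i_0$ is quiet. So $f$ multiplies $q_{i_0}$ by $-(1+b(u',v'))$, where
$(u',v')$ are the coordinates of $f(p_{i_0})$ in $S\times S$. This shows that
$\hat q_{i_0+1}\ge0.8$, and in particular $i_0+1<i_1$. Since $|q_{i_0+1}|<5$, it
also shows that $b(u',v')<9$. Hence $(u',v')\in D(2\eta)$ and
$(u_{i_0+1},v_{i_0+1})\in D(3\eta)$.

Consider the two boxes in $M$, one for each sign of $x_1$, defined by
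\begin{equation}\label{box}
(u,v)\in D(3\eta),\qquad |q|\le1,\qquad z\in Q_0',\qquad |X|\le1 .
\end{equation}
On each of them $\alpha=k=0$, and by (T3) $f$ is the linear map
\begin{equation}\label{L}
L(u,v,q,z,X)=(v/4,\ u/4,\ -q,\ Az,\ -\lambda X).
\end{equation}
By (Q), $z_i\in Q_0'$ for $i_0<i<i_1$. By \eqref{L} and induction,
$(u_i,v_i)\in D(3\eta)$ for these $i$. So the points $p_i$ with $i_0<i<i_1$ lie
in one of the boxes. Sublemma \ref{parity} now says that $\hat q_{i_0+1}$ and
$\hat q_{i_1}$ have the same sign, a contradiction.
\end{proof}

\begin{sublemma}\label{parity}
Let $g$ be sufficiently $C^1$-close to $f$. Let $p_0,\dots,p_n$ be a piece of an
orbit of $g$, with $p_0,\dots,p_{n-1}$ in a box \eqref{box}. If
$|q_0|,|q_n|\ge1/2$, then $(-1)^nq_0q_n>0$.
\end{sublemma}

\begin{proof}
Since $1$ is not an eigenvalue of $L$, the map $g$ has a fixed point $p_*$ near
the origin of the box. Put $d_i=p_i-p_*$. These vectors are bounded independently
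of the orbit. The box is convex, so $d_{i+1}=(L+\Delta_i)d_i$ for $0\le i<n$,
where the matrices $\Delta_i$ are uniformly small. Put $\Delta_i=0$ for all other
$i\in\Z$.

Write $L=(-1)\oplus H$, where the first block acts on $q$. The matrix $H$ has no
eigenvalue of modulus one. We look for covectors $\ell_i=dq+\theta_i$, with
$\theta_i(\partial_q)=0$, such that
\begin{equation}\label{ell}
\ell_{i+1}\circ(L+\Delta_i)=-a_i\ell_i .
\end{equation}
Evaluating on $\partial_q$ gives $a_i=1-\ell_{i+1}(\Delta_i\partial_q)$. The
remaining part of \eqref{ell}, on the subspace $\ker dq$, reads
$$
\theta_{i+1}H+\theta_i=(1-a_i)\theta_i-\ell_{i+1}\Delta_i .
$$
The left side is an invertible operator on bounded sequences, because $H$ is
hyperbolic. On the unit ball, the right side is small and has a small Lipschitz
constant. By the contraction principle there is a solution with all $\theta_i$
small. Then all $a_i$ are positive.

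By \eqref{ell}, $\ell_n(d_n)$ has the sign of $(-1)^n\ell_0(d_0)$. Finally,
$|\ell_i(d_i)-q_i|<1/2$, since $\theta_i$ and $p_*$ are small.
\end{proof}

\section{Topological quasi-stability}\label{S4}

Let $f$ be dynamically coherent. For nearby points $x$ and $y$, let $[x,y]$ be
the point of $\W^u_\loc(x)\cap\W^{cs}_\loc(y)$. Let $D(x,y)$ be its distance from
$x$ in the unstable leaf. There is $\mu>1$ with
$$
D(f(x),f(y))\ge\mu D(x,y),
$$
and $D(x,y)$ does not change when $y$ moves slightly in its center leaf. We
obtain two facts about center $\ve$-pseudo-orbits $(x_n)$ and $(y_n)$ that are
$\ve$-close for $n\ge0$, with $\ve$ small.
\begin{enumerate}
\item[(F1)] If $y_n\in\W^{cs}_\loc(x_n)$ for one $n\ge0$, then this holds for all
$n\ge0$.
\item[(F2)] If $x_{n+1}=f(x_n)$ for all large $n$, then
$y_0\in\W^{cs}_\loc(x_0)$.
\end{enumerate}
Indeed, (F1) holds because $\W^{cs}$ is invariant and saturated by center leaves.
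For (F2), the bounded sequence $D(x_n,y_n)$ eventually grows at the rate $\mu$,
so it is eventually zero, and (F1) applies.

\begin{proof}[Proof of Theorem B]
Suppose that $f$ is plaque expansive. We use the center shadowing lemma
(\cite[Lemma 7A.2]{HPS}, \cite{KT}): for each $\ve'>0$, every pseudo-orbit with
small enough jumps is $\ve'$-shadowed by a center $\ve'$-pseudo-orbit. Let $g$ be
$C^0$-close to $f$, and let $(y_n)$ be such a shadow of $(g^nx)$. Define $\pi(x)$
to be the point of $\W^c_\loc(y_0)\cap\Sigma(x)$.

For small $\ve'$, plaque expansivity shows that $\pi(x)$ does not depend on the
shadow. A pointwise limit of shadows is a shadow, so $\pi$ is continuous. Both
$f(\pi(x))$ and $\pi(g(x))$ lie in $\W^c_{C\ve'}(y_1)$, which gives \eqref{pi}.

Conversely, suppose that $f$ is topologically quasi-stable along $\W^c$ but not
plaque expansive. Fix a small $\ve$, and let $\eta\ll\ve$. There are center
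$\eta$-pseudo-orbits $(x_n)$ and $(y_n)$ that $\eta$-shadow each other, with
$y_0\notin\W^c_\loc(x_0)$. Reversing time if necessary, we may assume that
\begin{equation}\label{notcs}
y_0\notin\W^{cs}_\loc(x_0).
\end{equation}

Take $g$, $\mathcal S$ and $\chi$ from Lemma \ref{horseshoe} below. If $\eta$ is
small, $g$ admits a continuous map $\pi$ satisfying \eqref{pi}. For $N\ge1$,
consider two $2\eta$-pseudo-orbits. Both equal $x_n$ for $n<N$. For $n\ge N$, the
first is $f^{n-N}(x_N)$ and the second is $f^{n-N}(y_N)$.

Let $\omega^N,\hat\omega^N\in\mathcal S$ be their codes, and let $\omega$ be the
code of $(x_n)$. The three codes agree at all times $n<N$. Hence $\chi(\omega^N)$
and $\chi(\hat\omega^N)$ both converge to $\chi(\omega)$.

The sequence $\pi(g^n\chi(\omega^N))$ is a center $\ve$-pseudo-orbit. It is
$2\ve$-close to the center pseudo-orbit that follows $(x_n)$ up to time $N$ and
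then the orbit of $x_N$. Likewise, $\pi(g^n\chi(\hat\omega^N))$ is $2\ve$-close
to the center pseudo-orbit that follows $(y_n)$ up to time $N$ and then the orbit
of $y_N$. By (F2),
$$
\pi(\chi(\omega^N))\in\W^{cs}_{C\ve}(x_0),\qquad
\pi(\chi(\hat\omega^N))\in\W^{cs}_{C\ve}(y_0).
$$
Letting $N\to\infty$, we find that $\pi(\chi(\omega))$ lies in both of these
closed disks. This contradicts \eqref{notcs}.
\end{proof}

\begin{lemma}\label{horseshoe}
Let $\eta>0$ be small, and let $P$ be a finite $\eta$-dense subset of $M$. Code
each point of $M$ by a fixed choice of a point of $P$ within distance $\eta$.
There are a subshift $\mathcal S\subset P^\Z$ that contains the code of every
$2\eta$-pseudo-orbit, a diffeomorphism $g$ with $d(f,g)\le C\eta$, and a
continuous map $\chi:\mathcal S\to M$, such that
$$
d(g^n\chi(\omega),\omega_n)\le\eta\qquad\text{for all }\omega\in\mathcal S,\ n\in\Z.
$$
\end{lemma}

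\begin{proof}
Call $e=(p,p')\in P\times P$ an edge if $d(f(p),p')\le(\|Df\|+3)\eta$, and let
$\mathcal S$ be the subshift defined by these edges. Let $d=\dim M\ge3$. Around
the points $p\in P$ choose disjoint cubes $K_p\cong[-1,1]\times[-1,1]^{d-1}$ of
diameter less than $\eta$. For each edge $e=(p,p')$ choose cells
$$
H_e=I_e\times[-1,1]^{d-1}\subset K_p,\qquad V_e=[-1,1]\times J_e\subset K_{p'},
$$
so that the $H_e$ are pairwise disjoint and the $V_e$ are pairwise disjoint. Let
$a_e:H_e\to V_e$ be an affine product bijection that expands the first factor and
contracts the second. Choose it so that $a_e\circ f^{-1}$ preserves the local
orientation.

There is a diffeomorphism $k$ with $d(k,\id)\le C\eta$ and $k\circ f=a_e$ on each
$H_e$. To construct it, shrink the cells $f(H_e)$ to tiny cells around distinct
points, by a diffeomorphism supported in disjoint neighborhoods of them. Do the
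same for the cells $V_e$, using other points. Join corresponding points by
pairwise disjoint arcs of diameter at most $C\eta$, which is possible as $d\ge3$.
Apply the disk theorem in disjoint thin neighborhoods of these arcs, and then
undo the shrinking of the $V_e$.

Put $g=k\circ f$. For each $\omega\in\mathcal S$ there is exactly one point
$\chi(\omega)$ whose $n$th iterate lies in $H_{(\omega_n,\omega_{n+1})}$ for all
$n$. As for any affine horseshoe, $\chi$ is continuous.
\end{proof}

\section{Structural quasi-stability}\label{S5}

Plaque expansivity implies structural quasi-stability by Theorem \ref{hps}. To
prove the converses, we find an orbit of a perturbation that has two different
shadows, and apply the following lemma.

\begin{lemma}\label{shadow}
Let $f$ have a center foliation. There is $C$ such that the following holds for
all small $\ve_1>0$ and all $g$ sufficiently $C^1$-close to $f$. Let $h$ be as in
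Theorem \ref{hps} with $\ve\le\ve_1$. Let $(w_n)$ be an orbit of $g$ that is
$\ve_1$-shadowed by a center $\ve_1$-pseudo-orbit $(y_n)$ of $f$. Then:
\begin{enumerate}
\item[{\rm(a)}] $w_0\in h(\W^c_{C\ve_1}(y_0))$;
\item[{\rm(b)}] if a homeomorphism $\pi$ satisfies \eqref{pi} with $\ve=\ve_1$,
then $\pi(w_0)\in\W^c_{C\ve_1}(y_0)$.
\end{enumerate}
In particular, no such $\pi$ exists if $(w_n)$ has two such shadows $(y_n)$ and
$(y'_n)$ with $y'_0\notin\W^c_\loc(y_0)$.
\end{lemma}

\begin{proof}
The disk $h(\W^c_\loc(y_n))$ meets $\Sigma(w_n)$ at a point
$h(y_n')=\exp_{w_n}v_n$, with $y_n'\in\W^c_{C\ve_1}(y_n)$. The point
$g(h(y_n'))=h(F(y_n'))$ lies in the next disk, which is almost tangent to $E^c$.
So, in the exponential chart at $w_{n+1}$, the chord from it to $h(y'_{n+1})$ is
almost parallel to $E^c$. Let $c_n$ be the $E^c$ component of this chord. Then
$$
\|v_{n+1}-Dfv_n-c_n\|\le\kappa(\|v_n\|+\|c_n\|),
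$$
where $\kappa\to0$ as $\ve_1\to0$ and $g\to f$. Sublemma \ref{linear} gives
$v_n=0$ for all $n$. This proves (a).

For (b), let $x'\in M$. The $g$-orbit of $\pi^{-1}(x')$ is shadowed by its image
under $\pi$. So (a) gives $\pi^{-1}(x')=h(\psi(x'))$ for a point
$\psi(x')\in\W^c_{C\ve_1}(x')$. Since $h$ embeds plaques, $\psi$ is continuous on
each plaque, and it moves points by at most $C\ve_1$. By Brouwer's theorem, each
$x\in M$ is of the form $\psi(x')$ with $x'\in\W^c_{C\ve_1}(x)$. Thus
$\pi(h(x))=x'\in\W^c_{C\ve_1}(x)$. Now apply this to the point $x=y_0'$ found in
(a).
\end{proof}

\begin{sublemma}\label{linear}
There is $C_2$ such that the following holds for every pseudo-orbit $(w_n)$ of
$f$ with small enough jumps. For all bounded sequences $v_n\in E^{su}_{w_n}$ and
$c_n\in E^c_{w_{n+1}}$,
$$
\sup_n\|v_n\|+\sup_n\|c_n\|\le C_2\sup_n\|v_{n+1}-Dfv_n-c_n\|.
$$
Here $Dfv_n$ is carried to $w_{n+1}$ by parallel transport.
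\end{sublemma}

\begin{proof}
Let $E$ be the supremum on the right. Let $V^s$, $V^u$ and $V^c$ be the suprema
of the norms of the stable part of $v_n$, its unstable part, and $c_n$. Project
$v_{n+1}-Dfv_n-c_n$ to the three bundles. For some $\mu>1$ we get
$$
V^s\le\mu^{-1}V^s+E',\qquad \mu V^u\le V^u+E',\qquad V^c\le E',
$$
where $E'=CE+\kappa(V^s+V^u)$. By continuity of the splitting, $\kappa$ tends to
zero with the size of the jumps. The estimate follows.
\end{proof}

\subsection{Products with an Anosov automorphism}

\begin{proof}[Proof of Theorem C]
If $f$ is plaque expansive, then so is $f\times A^k$, and Theorem \ref{hps}
applies.

Suppose that $f$ is not plaque expansive. Let $X_1,\dots,X_l$ be smooth vector
fields that span $TM$. For $\theta\in\R^l$, let $\psi_\theta$ be the time one map
of $\sum\theta_iX_i$. By compactness there is a finite set $\mathcal T\subset\R^l$
with the following property for all small $\rho$. If
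$d(x,x')\le(\|Df\|+1)\rho$, then
$$
d(\psi_{\rho\theta}(x),x')\le\rho\quad\text{for some }\theta\in\mathcal T.
$$
For large $k$, there are disjoint closed sets $U_\theta\subset\T^2$,
$\theta\in\mathcal T$, through which $A^k$ realizes every itinerary. Choose a
smooth map $\theta:\T^2\to\R^l$ that takes the value $\theta$ on $U_\theta$, and
put
$$
g_\rho(x,z)=\bigl(\psi_{\rho\theta(z)}(f(x)),\ A^kz\bigr).
$$
Then $g_\rho\to f\times A^k$ in the $C^r$ topology as $\rho\to0$.

Take center $\rho$-pseudo-orbits $(x_n)$ and $(y_n)$ of $f$ that $\rho$-shadow
each other, with $y_0\notin\W^c_\loc(x_0)$. If $d(w_n,x_n)\le\rho$, we can choose
$\theta_n\in\mathcal T$ so that $w_{n+1}=\psi_{\rho\theta_n}(f(w_n))$ satisfies
$d(w_{n+1},x_{n+1})\le\rho$. Start at time $-N$ with $w_{-N}=x_{-N}$, and realize
the itinerary $(\theta_n)$ by an orbit of $A^k$. A limit as $N\to\infty$ gives an
orbit $(w_n,z_n)_{n\in\Z}$ of $g_\rho$ with $d(w_n,x_n)\le\rho$.

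This orbit is shadowed by both $(x_n,z_n)$ and $(y_n,z_n)$. By Lemma
\ref{shadow}, $f\times A^k$ is not $C^r$ structurally quasi-stable.
\end{proof}

\subsection{One dimensional center}

\begin{proof}[Proof of Theorem D]
Suppose that $f$ is not plaque expansive. Let $X^c$ be the positive unit vector
field in $E^c$, and let $\varphi^t$ be its flow along $\W^c$. Fix a small $\ve_1$
as in Lemma \ref{shadow}, and fix $\delta\ll\ve_1$.

\smallskip
\emph{Step 1. Asymptotic half-leaves.}
For every small $\rho$ there are center pseudo-orbits $(x_n)$ and $(y_n)$, in
different plaques, whose jumps and distances are much smaller than $\rho$.
Replacing $f$ by $f^{-1}$ if necessary, we may assume that
$y_0\notin\W^{cs}_\loc(x_0)$ for arbitrarily small $\rho$. Replace $y_n$ by
$[x_n,y_n]$, as defined in Section \ref{S4}. The new sequence is again a center
pseudo-orbit, and by (F1)
$$
y_n\in\W^u_\loc(x_n)\setminus\{x_n\}\qquad(n\ge0).
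$$

Follow $y_n$ along its center leaf to obtain points
$y_n(t)\in\W^u_\loc(\varphi^tx_n)$. Let $D_n(t)>0$ be the unstable distance
between $y_n(t)$ and $\varphi^tx_n$. This is defined and continuous as long as
$D_n(t)\le2\delta$. Let $I_n$ be the maximal interval around $0$ on which
$D_n<\delta$. Define increasing homeomorphisms $f_n$ of $\R$ by
$f(\varphi^tx_n)=\varphi^{f_n(t)}x_{n+1}$, where $|f_n(0)|\le\rho/2$.

For small $\rho$, we have $f_n(0)\in I_{n+1}$ and $y_{n+1}(f_n(0))=f(y_n)$.
Pulling back the curve $y_{n+1}(\cdot)$ by $f$, we get
$$
f_n^{-1}(I_{n+1})\subset I_n,\qquad
D_n\le\mu^{-1}D_{n+1}\circ f_n\ \text{ on }f_n^{-1}(I_{n+1}).
$$
So the intervals $J_n=(f_{n-1}\circ\dots\circ f_0)^{-1}(I_n)$ are nonempty and
nested, and $D_0<\delta\mu^{-n}$ on $J_n$. The function $D_0$ is positive on the
closure of $I_0$. Hence $J_n$ leaves every compact set.

It follows that the $J_n$ are all unbounded on the same side, and that their
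other endpoints tend to infinity on that side. Reversing the orientation if
necessary, we may assume that this is the positive side for arbitrarily small
$\rho$. After a shift of the index $n$, we have
\begin{equation}\label{half}
I_n\supset[0,\infty)\ \ (n\ge0),\qquad I_0=(-a,\infty),\qquad D_0(-a)=\delta
\end{equation}
for some finite $a>0$.

\smallskip
\emph{Step 2. The perturbation.}
Fix $\kappa>0$, small compared with $1/C_2$. Let $\U$ be a $C^1$ neighborhood of
$f$ in which Lemma \ref{shadow} holds and Theorem \ref{hps} holds with a very
small $\ve\ll\delta$, depending on $\kappa$. Put
$$
\U_\rho=\{g\in\U:\ d(g,\varphi^\rho\circ f)<\kappa\rho\}.
$$
This set is $C^1$ open. Let $X$ be a smooth vector field with
$\|X-X^c\|<\kappa/2$. For small $\rho$, the set $\U_\rho$ contains
$X^\rho\circ f$, and these maps tend to $f$ in the $C^r$ topology.

Let $g\in\U_\rho$, and put $x=\varphi^1x_0$ and $w_n=g^n(h(x))$. Let
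$x_n'=\exp_{w_n}v_n$ be the point where $\W^c_\loc(F^nx)$ meets $\Sigma(w_n)$.
Then $x'_{n+1}=\varphi^{t_n}(f(x'_n))$ with $|t_n|\le C\ve$. In the exponential
chart at $w_{n+1}$,
\begin{align*}
f(w_n)&=-\rho X^c+O(\kappa\rho),\\
f(x_n')&=f(w_n)+Dfv_n+O(\kappa\|v_n\|),\\
v_{n+1}&=f(x_n')+t_nX^c+O(\kappa|t_n|).
\end{align*}
Therefore
$$
\|v_{n+1}-Dfv_n-(t_n-\rho)X^c\|\le C\kappa\bigl(\|v_n\|+|t_n-\rho|+\rho\bigr).
$$
By Sublemma \ref{linear}, $|t_n-\rho|\le\rho/2$ for all $n\in\Z$.

\smallskip
\emph{Step 3. Two shadows.}
For $n\ge0$ write $x_n'=\varphi^{s_n}x_n$, where $s_0$ is close to $1$ and
$s_{n+1}=f_n(s_n)+t_n$. Each $f_n$ is increasing, with $f_n(0)\ge-\rho/2$, and
$t_n\ge\rho/2$. So $s_n\ge0$ for all $n\ge0$. By \eqref{half}, the point
$y_n'=y_n(s_n)$ is defined, and its unstable distance from $x_n'$ is less than
$\delta$.

For $n<0$, obtain $y_n'$ from $y'_{n+1}$ by sliding it along its center leaf to
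$\W^u_\loc(f(x_n'))$ and applying $f^{-1}$. For small $\rho$, the sliding keeps
the unstable distance below $\mu\delta$, and $f^{-1}$ brings it below $\delta$
again.

Thus $(x_n')$ and $(y_n')$ are center $\ve_1$-pseudo-orbits in different plaques,
and both $\ve_1$-shadow $(w_n)$. By Lemma \ref{shadow}, $f$ is not $C^r$
structurally quasi-stable.

\smallskip
\emph{Step 4. Failure of unique integrability.}
Consider the closed set
$$
\mathcal M=\bigl\{t\in[-a,\infty):\
h(\varphi^tx_0)\in h\bigl(\W^c_{\rho_0/2}(y_0(t))\bigr)\bigr\}.
$$
It contains $t=1$, by Lemma \ref{shadow}(a) applied to $(y_n')$. For
$t\in\mathcal M$, the corresponding point of $\W^c_{\rho_0/2}(y_0(t))$ is within
$2\ve$ of $\varphi^tx_0$. So it lies in the interior of that arc.

If $E^c_g$ were uniquely integrable, two curves tangent to it would coincide near
any common point. Then $\mathcal M$ would also be open, so it would contain $-a$.
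But $D_0(-a)=\delta$, so the plaque of $y_0(-a)$ is at distance at least
$\delta/C>2\ve$ from $\varphi^{-a}x_0$. This is a contradiction. Hence $E^c_g$ is
not uniquely integrable, and the union of the sets $\U_\rho$ over small $\rho$ is
the required open set.
\end{proof}

\end{document}
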